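# Kato's main conjecture at every Eisenstein prime, and rank-zero converse theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kato's Iwasawa main conjecture for every newform of weight at least two, at every prime where its Galois representation is residually reducible. There is no hypothesis on the level, the nebentypus or the behaviour at $p$, and $p=2$ is allowed. The rank-zero $p$-converse follows for all such forms of even weight. In particular, the $2$-converse of Burungale and Tian for elliptic curves with abelian two-division field holds over every abelian number field.

## 1. Introduction

Fix a prime $p$ and embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and $\overline{\mathbb Q}_p$. Let $F/\mathbb Q_p$ be finite, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. We enlarge $F$ whenever convenient. Put $\zeta_m=e^{2\pi i/m}$ and $\widetilde\Lambda=\mathcal O[[\mathrm{Gal}(\mathbb Q(\mu_{p^\infty})/\mathbb Q)]]$.

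Let $f$ be a newform of weight $k\ge2$, of any level and nebentypus. Let $V_f$ be its Galois representation, normalized by $L(V_f,s)=L(f,s)$. Call $f$ *residually reducible* if the reduction of $V_f$ is reducible over $\overline{\mathbb F}_p$. For a stable lattice $T\subset V_f$ put
$$\mathbb H^i(T)=\varprojlim_n H^i(\mathbb Z[\zeta_{p^n},1/p],j_*T).$$
Let $Z(f,T)\subset\mathbb H^1(T)[1/p]$ be the $\widetilde\Lambda$-span of Kato's zeta elements $\mathbf z_\gamma$ for $\gamma\in T$.

**Theorem A.** *Let $f$ be residually reducible and let $T\subset V_f$ be any stable lattice. Let $\mathfrak p$ be a height-one prime of $\widetilde\Lambda$, with $2\notin\mathfrak p$ if $p=2$. Then $Z(f,T)_{\mathfrak p}\subset\mathbb H^1(T)_{\mathfrak p}$, and*
$$\operatorname{length}\mathbb H^2(T)_{\mathfrak p}=\operatorname{length}\bigl(\mathbb H^1(T)_{\mathfrak p}/Z(f,T)_{\mathfrak p}\bigr).$$

This is Kato's main conjecture [K, Conjecture 12.10] for $f$.

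**Corollary B.** *If $f$ is residually reducible and $k$ is even, then*
$$H^1_{\mathrm f}(\mathbb Q,V_f(k/2))=0\quad\Longrightarrow\quad L(f,k/2)\ne0 .$$

**Corollary C.** *Let $E/\mathbb Q$ be an elliptic curve. Suppose that $p=2$ and $\mathbb Q(E[2])/\mathbb Q$ is abelian, or that $E$ has a rational $p$-isogeny. Let $K/\mathbb Q$ be finite abelian and let $\chi$ be a character of $\mathrm{Gal}(K/\mathbb Q)$. If $\chi$ does not occur in $\mathrm{Sel}_{p^\infty}(E/K)^\vee\otimes\overline{\mathbb Q}_p$, then $L(E,\chi,1)\ne0$. In particular, if $\mathrm{Sel}_{p^\infty}(E/K)$ is finite, then $L(E/K,1)\neq0$.*

### Previous results

Burungale and Tian [BT2, Theorem A] proved Corollary C for $p=2$ and $K=\mathbb Q$. For their curves of root number $+1$, they also proved the equality of Theorem A at one prime $\mathfrak p$, that of the central point. They follow manuscripts of OpenAI, which announce the $p$-converse in coranks zero and one for all elliptic curves over $\mathbb Q$ and all $p$; see [OA], [No].

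Kato [K] proved one inequality in his conjecture. The equality is known in the following settings.

- For CM forms it holds after inverting $p$ [BT1].
- For odd $p$ and irreducible residual representation, it holds under further hypotheses; see for instance [SU], [FoW], [CLW].
- For elliptic curves at odd Eisenstein primes of good reduction, Mazur's form of the conjecture is due to Greenberg–Vatsal [GV], Castella–Grossi–Skinner [CGS] and Keller–Yin [KY]. There are extensions to some other ordinary or potentially ordinary cases [KY], [Tw].

### What is new

To my knowledge, Theorem A was not known for non-CM forms at $p=2$, or at Eisenstein primes that are not potentially ordinary. It covers, for example, Ramanujan's $\Delta$ at $p=2,3,5,7,691$. Corollaries B and C allow arbitrary even weight, coefficient field and Dirichlet twist, so they are not contained in the announced converse for elliptic curves over $\mathbb Q$.

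We do not treat irreducible residual representations or corank one. We use neither the OpenAI manuscripts nor the converse theorem of [BT2].

### Method

As in [GV] and [KLP], we combine Kato's inequality with a computation of $\mu$- and $\lambda$-invariants. The difficulty is to obtain a congruence with an Eisenstein series when multiplicity one fails.

The Beilinson–Kato classes define a zeta map on the cohomology of the open modular curve, an idea of Fukaya–Kato [FK] developed by Nakamura [Na]. On the boundary this map is a cyclotomic unit times a Kubota–Leopoldt function (§3). For related congruences see [FK] and [RR].

We turn the zeta map into an endomorphism. If the desired congruence failed, its Fitting decomposition would split off a purely cuspidal summand from the integral cohomology of the modular tower. The main new step, Theorem 4.1, shows that there is no such summand at an Eisenstein prime. Finally, §6 removes a local error term from Kato's inequality, using a variant of the twist deformation in [BT2].

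## 2. Iwasawa cohomology

### 2.1. Notation and Kato's theorems

Let $S$ be a finite set of primes containing $2$, $3$, $p$ and the primes dividing the level of $f$. Put $G_S=G_{\mathbb Q,S}$. An *$S$-level* is a multiple $N$ of $4$ whose set of prime factors is $S$.

Write $\iota$ for complex conjugation and $\kappa$ for the cyclotomic character. Let $\sigma_a\in\mathrm{Gal}(\mathbb Q(\mu_{p^\infty})/\mathbb Q)$ correspond to $a\in\mathbb Z_p^\times$. Tate twists are trivialized by $(\zeta_{p^n})_n$.

Let $\Lambda=\mathcal O[[1+2p\mathbb Z_p]]\cong\mathcal O[[t]]$. Let $\mathcal R$ be the completion of $\Lambda_{(\varpi)}$, and put $\mathcal K=\mathcal R[1/p]$. The residue field of $\mathcal R$ is $\mathbb F((t))$. For $s\in\mathcal R^\times$, let $\lambda(s)$ be the $t$-adic valuation of its reduction.

For a $G_S$-module $W$, finitely generated over $\mathcal O$ or $F$, let $\mathbf H^i(W)$ be the Iwasawa cohomology formed with $\mathbb Z[\zeta_{p^n},1/S]$. It vanishes for $i\ne1,2$. Write $\mathbf H^2_\ell(W)$ for the semilocal Iwasawa cohomology at $\ell$.

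Let $g$ be a newform of weight $k$, and $g^*$ its complex conjugate. We use the following from [K, Theorems 12.4 and 12.5]; for CM forms see also [BT1].

**(K1)** $\mathbb H^1(V_g)$ is free of rank one over $\widetilde\Lambda[1/p]$. The modules $\mathbb H^2(V_g)$ and $\mathbb H^1(V_g)/Z(g)$ are torsion, where $Z(g)$ is the span of all $\mathbf z_\gamma$.

**(K2)** The map $\gamma\mapsto\mathbf z_\gamma$ is linear, and $\mathbf z_{\iota\gamma}=-\sigma_{-1}\mathbf z_\gamma$. Let $1\le r\le k-1$ and let $\gamma$ be a Betti class. The dual exponential $x$ of the image of $\mathbf z_\gamma$ in $H^1(\mathbb Q_p(\zeta_{p^n}),V_g(k-r))$ is algebraic. For every character $\chi$ modulo $p^n$,
$$\sum_a\chi(a)\operatorname{per}(\sigma_ax)^\pm=(2\pi i)^{k-r-1}L_{\{p\}}(g^*,\chi,r)\,\gamma^\pm,\qquad \pm=(-1)^{k-r-1}\chi(-1).$$

**(K3)** At each height-one prime not containing $p$,
$$\operatorname{length}\mathbb H^2(V_g)\le\operatorname{length}\bigl(\mathbb H^1(V_g)/Z(g)\bigr)+\operatorname{length}\mathbf H^2_p(V_g).$$

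Almost all the $L$-values in (K2) are non-zero [K, 13.5]. By (K1), an element of $\mathbb H^1(V_g)$ is therefore determined by its dual exponentials for $r=k-1$.

Suppose that $g$ is unramified outside $S$, and put $W_g=V_g(k)$. Localization gives $\mathbf H^1=\mathbb H^1$ and an exact sequence
$$0\to\mathbb H^2\to\mathbf H^2\to\bigoplus_{\ell\in S\setminus\{p\}}\mathbf H^2_\ell\to0.$$
By local duality and local–global compatibility, the characteristic ideal of $\mathbf H^2_\ell(W_g)$ is generated by
$$\mathcal E_\ell=1-\overline{a_\ell(g)}\,\sigma_\ell^{-1}+\overline{\epsilon_g(\ell)}\,\ell^{k-1}\sigma_\ell^{-2},$$
where $\epsilon_g$ is the nebentypus.

Define $z:W_g\to\mathbf H^1(W_g)$ to be the Tate twist of Kato's map, multiplied by $\prod_{\ell\in S\setminus\{p\}}\mathcal E_\ell$. Let $Z_g$ be the span of its image. For a character $\theta$ of the torsion subgroup of $\mathbb Z_p^\times$, let $\mathscr L_g^\theta$ generate the fractional ideal
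$$\operatorname{char}\bigl(\mathbf H^1(W_g)/Z_g\bigr)^\theta\cdot\bigl(\operatorname{char}\mathbf H^2(W_g)^\theta\bigr)^{-1}$$
of $\Lambda[1/p]$. The factors $\mathcal E_\ell$ cancel in this ratio. So Theorem A at the primes not containing $p$ says that every $\mathscr L_f^\theta$ is a unit.

Call a representation *cuspidal* if, after extending scalars, it is a direct sum of representations $W_g$. The $W_g$ are absolutely irreducible and pairwise non-isomorphic. Hence $z$ extends uniquely to a natural transformation $W\to\mathbf H^1(W)$ on cuspidal representations.

### 2.2. Residually reducible modules

Let $\chi_1\oplus\chi_2$ be the semisimplified reduction of $W_f$. Let $\mathcal C$ be the category of finitely generated $\mathcal O$-modules with continuous $G_S$-action whose simple subquotients are among $\chi_1,\chi_2$.

If $p$ is odd, fix a character $\eta$ of $\mu_{p-1}\subset\mathbb Z_p^\times$ and put $\varepsilon=(1-\eta(-1)\iota)/2$. If $p=2$, put $\varepsilon=1$, and let a superscript $\eta$ denote the whole module. Define
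$$\mathcal H(W)=\mathbf H^1(W)^\eta\otimes_\Lambda\mathcal R .$$

**Lemma 2.1.** *For $W\in\mathcal C$ we have $\mathbf H^2(W)\otimes_\Lambda\mathcal R=0$. The functor $\mathcal H$ is exact on $\mathcal C$, and $\dim_{\mathbb F((t))}\mathcal H(\chi_i)=\dim_{\mathbb F}\varepsilon\chi_i$.*

*Proof.* The functor $\mathbf H^2$ is right exact. For a suitable $S$-level $N$, each $\chi_i$ is a quotient of the induction of $\mathbb F(1)$ from $\mathbb Q(\zeta_N)$. The groups $H^2(\mathbb Z[\zeta_{Np^n},1/S],\mu_p)$ have bounded order, by Ferrero–Washington [FeW] and because the primes of $S$ are finitely decomposed. So $\mathbf H^2(\chi_i)$ is finite.

The first assertion follows by dévissage and Nakayama's lemma, and it implies the second. The third is the global Euler characteristic formula, applied over $\mathbb Q(i)$ when $p=2$. ∎

Let $W\in\mathcal C$ be free over $A$, where $A=\mathcal O$ or $\mathbb F$. Let $\phi:\mathcal R\otimes\varepsilon W\to\mathcal H(W)$ be an isomorphism. The $\eta$-part of the Iwasawa cohomology complex is perfect over the regular ring $A[[t]]$. Its inverse determinant is a free $A[[t]]$-module of rank one that spans $\det\mathcal H(W)$. Using a basis of it, and a basis of $\det\varepsilon W$, we obtain
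$$\det\phi\in(A\otimes\mathcal R)^\times/A[[t]]^\times .$$
Let $d(W,\phi)$ be the $t$-adic valuation of its image in $\mathbb F((t))^\times$. The standard properties of determinants give the following.

**(D1)** The integer $d$ is unchanged by reduction modulo $\varpi$. It is additive in short exact sequences compatible with $\phi$. It is unchanged if $\phi$ is composed with an automorphism that is unipotent modulo $\varpi$.

**(D2)** Suppose that $A=\mathcal O$, and that $\phi$ comes from a map $\varepsilon W\to\mathbf H^1(W)^\eta[1/p]$ whose image spans the $\Lambda[1/p]$-module $Z$. Then
$$d(W,\phi)=\dim_F\bigl(\mathbf H^1(W)^\eta[1/p]/Z\bigr)-\dim_F\mathbf H^2(W)^\eta[1/p].$$

### 2.3. Cyclotomic units

Let $N$ be an $S$-level and write $L=Np^n$. Choose $c>1$ with $c\equiv1\pmod N$. Then $c^a-c^b\sigma_c$ is a unit of $\mathcal R$ for all integers $a,b$.

Fix a union $\Sigma$ of cosets of $1+2p\mathbb Z_p$, containing $1$, with $\mathbb Z_p^\times=\Sigma\sqcup-\Sigma$. Put $B_L(a)=\frac L2B_2(\{a/L\})$, where $B_2$ is the second Bernoulli polynomial.

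A *boundary module* is a finitely generated $\mathcal O$-module $D$ with two commuting actions: one of $\mathrm{Gal}(\mathbb Q(\zeta_N)/\mathbb Q)$, and one of $(\mathbb Z/N)^\times$, written $a\mapsto A_a$. Define $u:D(1)\to\mathbf H^1(D(1))$ and an operator $\Theta$ by
$$u(x)=\Bigl(\operatorname{cor}_{\mathbb Q(\zeta_L)/\mathbb Q(\zeta_{p^n})}\bigl((1-\zeta_L)\otimes x\bigr)\Bigr)_n,\qquad 
\Theta=\Bigl(\sum_{a\in(\mathbb Z/L)^\times,\ a\in\Sigma}B_L(a)A_a\sigma_a^{-1}\Bigr)_n .$$
The numbers $c^2B_L(a)-B_L(ca)$ are integers. So $(c^2-\sigma_c)\Theta$ is integral, and $\Theta$ acts on $\mathbf H^1(D(1))\otimes\mathcal R$. Both $u$ and $\Theta$ are functorial in $D$. By the distribution relations they do not depend on $N$. When $A_a=\psi(a)$ for a character $\psi$, write $\Theta_\psi$ for $\Theta$.

We use the following classical results. Let $\psi$ be a character modulo $N$ of order prime to $p$. In (C1) and (C2), a superscript $+$ denotes the part where $\sigma_{-1}=\psi(-1)$.

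**(C1)** The modules $\mathbf H^1(F(\psi)(1))^+/\langle u(1)^+\rangle$ and $\mathbf H^2(F(\psi)(1))^+$ are torsion, with the same characteristic ideal.

**(C2)** The modules $\mathbf H^i(F(\psi)(2))^+$ are torsion, and $\operatorname{char}\mathbf H^2/\operatorname{char}\mathbf H^1$ is generated by $\Theta_\psi$.

**(C3)** Suppose that $p=2$ or $\psi(-1)=\eta(-1)$. Then the $\eta$-part of $\Theta_\psi$ is a unit of $\mathcal R$, and $u(1)\ne0$ in $\mathcal H(\mathbb F(\psi)(1))$.

Statements (C1) and (C2) are the two forms of the main conjecture for abelian fields [MW], [Gr]. For their cohomological formulation see [HK], [Fl1], [Fl2].

Statement (C3) follows from Ferrero–Washington. Up to sign, twist and Euler factors prime to $p$, the element $\Theta_\psi$ is one half of a Kubota–Leopoldt function. This half has $\mu=0$, also when $p=2$. Coleman's map takes $u(1)$ to $1\pm\sigma_{-1}$ times another such element, so $u(1)$ is not divisible by $\varpi$. See also Greither's appendix to [Fl1].

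Write $\chi_i=\bar\alpha_i\bar\kappa=\bar\beta_i\bar\kappa^2$, with $\alpha_i,\beta_i$ Dirichlet characters of order prime to $p$. Define maps $\phi_i:\mathcal R\otimes\varepsilon\chi_i\to\mathcal H(\chi_i)$ by
$$\phi_1=\Theta_{\beta_2}u,\qquad\phi_2=\Theta_{\beta_1}u .$$

**Lemma 2.2.** *The $\phi_i$ are isomorphisms, and $d(\chi_1,\phi_1)+d(\chi_2,\phi_2)=0$.*

*Proof.* Let $p$ be odd. Since $\chi_1\chi_2$ is odd, we may suppose that $\varepsilon\chi_1\neq0$ and $\varepsilon\chi_2=0$. Then $\alpha_1(-1)=\beta_2(-1)=\eta(-1)$. By (C3) and Lemma 2.1, both $\phi_i$ are isomorphisms. Lift $\chi_1$ to $\mathcal O(\alpha_1)(1)$ and $\chi_2$ to $\mathcal O(\beta_2)(2)$. Then (D2), (C1) and (C2) give
$$d(\chi_1,\phi_1)=\lambda(\Theta_{\beta_2}),\qquad d(\chi_2,\phi_2)=-\lambda(\Theta_{\beta_2}).$$

Let $p=2$. Then $\alpha_i=\beta_i$ is even, and (C3) again shows that the $\phi_i$ are isomorphisms. Apply (D2) to $\mathcal O(\alpha_i)(1)$ and $u$. The part where $\sigma_{-1}=1$ contributes $0$, by (C1). The part where $\sigma_{-1}=-1$ is a Tate twist of the part in (C2), so it contributes $-\lambda(\Theta_{\beta_i})$. Therefore
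$$d(\chi_1,\phi_1)=\lambda(\Theta_{\beta_2})-\lambda(\Theta_{\beta_1})=-d(\chi_2,\phi_2).\qquad∎$$

**Lemma 2.3.** *There is an isomorphism $\Phi:\mathcal R\otimes\varepsilon W\to\mathcal H(W)$ of functors on $\mathcal C$ that equals $\phi_i$ on $\chi_i$.*

*Proof.* Let $A$ run over the finite quotient rings of $\mathcal O[[G_S]]$ that lie in $\mathcal C$ as left modules. They form a countable directed system, and every finite object of $\mathcal C$ is a module over one of them.

Let $A_0$ be the image of $\mathcal O[[G_S]]$ in $\mathrm{End}(\chi_1\oplus\chi_2)$. It is $\mathbb F\times\mathbb F$ unless $\chi_1=\chi_2$, in which case it is $\mathbb F$ and $\phi_1=\phi_2$. So the $\phi_i$ define an element of $\mathcal H(A_0\varepsilon)$. By exactness it lifts to a compatible system $h_A\in\mathcal H(A\varepsilon)$.

For finite $W$ and $x\in\varepsilon W$, let $\Phi(x)$ be the image of $h_A$ under the map induced by $A\varepsilon\to W$, $a\mapsto ax$. This is linear and natural, and it equals $\phi_i$ on $\chi_i$. By the five lemma it is an isomorphism. For general $W$, pass to the limit over $W/\varpi^n$. ∎

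## 3. The zeta map on the open modular curve

Let $Y(N)/\mathbb Q$ classify triples $(E,P_1,P_2)$, with $P_1,P_2$ a basis of $E[N]$, as in [K, §1]. Let $\mathcal T$ be the $p$-adic Tate module of the universal curve. For an $S$-level $N$ put
$$M_{N,k}=H^1\bigl(Y(N)_{\overline{\mathbb Q}},\mathrm{Sym}^{k-2}\mathcal T\bigr)(2)\otimes\mathcal O,\qquad M_N=M_{N,2}.$$
By Manin–Drinfeld, $M_{N,k}[1/p]$ is the direct sum of a cuspidal representation and an Eisenstein part. The latter is a sum of characters.

The group $\mathrm{GL}_2(\mathbb Z/N)$ acts by push-forward. For $\ell\notin S$, let $T'_\ell$ and $S'_\ell$ be push-forward along the $\ell$-isogenies and along $[\ell]$. On each constituent $W_g$, arithmetic Frobenius $\mathrm{Fr}_\ell$ has trace $\ell T'_\ell$ and determinant $\ell^3S'_\ell$.

### 3.1. The cuspidal part

Let $w=P_1^jP_2^{k-2-j}$ with $0\le j\le k-2$. Let $\delta_N(w)\in M_{N,k}$ be the Poincaré dual of the path from $0$ to $i\infty$ with coefficient $w$ [K, §4].

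For $L=Np^n$, let $\pi_n:Y(L)\to Y(N)\otimes\mathbb Q(\zeta_{p^n})$ be given by the projection and the Weil pairing. Take the Chern class of the symbol of Siegel units $\{{}_cg_{1/L,0},{}_cg_{0,1/L}\}$, multiply it by $w$ modulo $p^n$, and push it forward by $\pi_n$. In the limit this gives Kato's class [K, §§2, 8]
$${}_c\mathbf z_N(w)\in\mathbf H^1(M_{N,k}).$$
In weight two we omit $w$.

The sheaf $\mathcal T/p$ is constant on the affine curve $Y(N)$. Hence
$$M_{N,k}/p=(M_N/p)\otimes\mathrm{Sym}^{k-2}\mathbb F_p^2,\qquad\delta_N(w)\equiv\delta_N\otimes w,\qquad{}_c\mathbf z_N(w)\equiv{}_c\mathbf z_N\otimes w. \tag{3.1}$$
Here $T'_\ell$ and $S'_\ell$ act on the first factor. By Manin's theorem, the translates $\xi\delta_N$ for $\xi\in\mathrm{GL}_2(\mathbb Z/N)$ generate $M_N$. By (3.1), the $\xi\delta_N(w)$ generate $M_{N,k}$.

The next statement is the full-level form of [K, Lemma 13.10]; compare [Na, §3].

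**Proposition 3.1.** *Let $\mathrm{pr}:M_{N,k}\to W$ be a Galois-equivariant map to a cuspidal representation. Then*
$$\mathrm{pr}({}_c\mathbf z_N(w))=(c^2-c^{-j}\sigma_c)(c^2-c^{j+2-k}\sigma_c)\,z(\mathrm{pr}\,\delta_N(w)).$$
*In particular, if $T$ is the image of $\mathrm{pr}$, then $z(T)\subset\mathbf H^1(T)\otimes_\Lambda\mathcal R$.*

*Proof.* We may take $W=W_g$. The multiplicity space of $W_g$ in the modular tower is an irreducible representation of $\mathrm{GL}_2(\mathbb A_f)$. So $\mathrm{pr}$ is a linear combination of Hecke correspondences followed by Kato's projection to $W_g$. We may assume that it is one such map. It is then compatible with the Betti and de Rham realizations.

Twist to $V_g(1)$ and project to the layer $\mathbb Q(\zeta_{p^n})$. The left side becomes the image under $\mathrm{pr}\circ\pi_{n*}$ of Kato's class ${}_{c,c}z^{(p)}_{L,L}(k,k-1,j+1)$. By [K, Theorems 9.5 and 4.6, and (4.2.4)], the dual exponential of that class is a modular form. The $+$ part of its period is
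$$\mathcal Z(k-1)\,\bigl(c^2-c^{k-1-j}\operatorname{diag}(c,1)^*\bigr)\bigl(c^2-c^{j+1}\operatorname{diag}(1,c)^*\bigr)\,\delta_L(w)^+,$$
where
$$\mathcal Z(s)=\prod_{\ell\notin S}\bigl(1-T'_\ell\ell^{-s}+S'_\ell\ell^{1-2s}\bigr)^{-1}.$$

The map $\pi_{n*}$ turns $T'_\ell$ and $S'_\ell$ into $T'_\ell\sigma_\ell^{-1}$ and $S'_\ell\sigma_\ell^{-2}$. It turns both diagonal operators into $\sigma_c$. It sends $\delta_L(w)$ to $\delta_N(w)$, placed on the component given by the chosen embedding of $\mathbb Q(\zeta_{p^n})$.

After applying $\mathrm{pr}$ and summing against a character $\chi$, the operator $\mathcal Z(k-1)$ therefore becomes $L_S(g^*,\chi,k-1)$. By (K2) and the definition of $z$, the right side has the same periods. So the two sides have the same dual exponentials at every layer, and they are equal.

For the last assertion, apply the formula to the maps $\mathrm{pr}\circ\xi$. The two factors involving $c$ are units of $\mathcal R$. ∎

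### 3.2. The boundary

Let $D_N$ be the free $\mathcal O$-module on the geometric cusps of $Y(N)$. The residue map $\mathrm{Res}:M_N\to D_N(1)$ kills the cuspidal part and is injective on the Eisenstein part.

The cusp $\infty$ is the Tate curve with basis $(q^{1/N},\zeta_N)$. For $a\in(\mathbb Z/N)^\times$, let $\tau_a$ be the corresponding Galois action on cusps, and let $S'_a$ multiply the basis by $a$. The operators $A_a=S'_a\tau_a^{-1}$ make $D_N$ a boundary module. They commute with $\mathrm{GL}_2(\mathbb Z/N)$, and $A_a\infty=\operatorname{diag}(a,1)\infty$.

The quotient of the Tate curve by $\mu_\ell$ gives the cusp $\tau_\ell\infty$. Its $\ell$ other quotients of degree $\ell$ give $A_\ell\infty$. Since $\mathrm{GL}_2(\mathbb Z/N)$ is transitive on cusps,
$$T'_\ell=\tau_\ell+\ell A_\ell,\qquad S'_\ell=\tau_\ell A_\ell\qquad\text{on }D_N. \tag{3.2}$$

**Proposition 3.2.** *Up to a universal sign, which we absorb into $u$,*
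$$\mathrm{Res}({}_c\mathbf z_N)=(c^2-\sigma_c)^2\,\Theta u(\mathrm{Res}\,\delta_N)\qquad\text{in }\mathbf H^1(D_N(1))\otimes\mathcal R .$$

*Proof.* The torsion of $H^1(\mathbb Z[\zeta_{p^n},1/S],D_N(1))$ is killed by $\sigma_c-c$, which is a unit of $\mathcal R$. So it suffices to prove the identity rationally at each layer. There ${}_c\mathbf z_N$ is $(c^2-\sigma_c)^2$ times the push-forward of $\{g_{1/L,0},g_{0,1/L}\}$, and residues of Chern classes are tame symbols.

Consider the Siegel unit attached to the point $q^{a/L}\zeta_L^b$ of the Tate curve. By [K, 1.9], it has order $B_L(a)$ in $q^{1/L}$. Modulo roots of unity, its leading coefficient is $1$ if $a\not\equiv0$, and $1-\zeta_L^b$ if $a\equiv0$. So the tame symbol is torsion except at cusps where $P_1$ or $P_2$ lies in $\mu_L$.

The closed cusps with $P_2\in\mu_L$ are the points $\operatorname{diag}(a,1)\infty$, for $a\in(\mathbb Z/L)^\times/\pm1$. Each has residue field $\mathbb Q(\zeta_L)$, and the tame symbol there is $(1-\zeta_L)^{\pm B_L(a)}$.

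The matrix $\xi_0=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ exchanges the two kinds of cusps and negates the symbol. In additive notation, the total tame symbol is thus
$$\pm(1-\xi_0)\sum_{a\in\Sigma}B_L(a)\operatorname{diag}(a,1)_*[1-\zeta_L]_\infty .$$

Push-forward by $\pi_n$ sends $[1-\zeta_L]_\infty$ to the $n$-th layer of $u(\infty)$. The matrix $\operatorname{diag}(a,1)$ raises the Weil pairing to the power $a$, so its push-forward becomes $\operatorname{diag}(a,1)_*\sigma_a^{-1}$. The matrix $\xi_0$ fixes the Weil pairing. We obtain $\pm\Theta u(\infty-\xi_0\infty)$. Finally, $\mathrm{Res}\,\delta_N=\pm(\infty-\xi_0\infty)$. ∎

## 4. Cuspidal projectors

In this section $H^1(Y)$ and $H^1_c(Y)$ denote Betti cohomology with coefficients in $\mathcal R$.

A *cuspidal projector* is a family of idempotents $e\in\mathrm{End}_{\mathcal R}H^1(Y(N))$, one for each $S$-level $N$, with two properties:

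1. $e$ is zero on the Eisenstein part;
2. $e$ commutes with every Galois-equivariant $\mathcal O$-linear map $H^1(Y(N),\mathcal O)\to H^1(Y(N'),\mathcal O)$.

By property 2, $e$ preserves the isotypic components. Its *support* is the set of weight-two newforms $g$ such that $e$ is non-zero on the copies of $V_g$.

**Theorem 4.1.** *If every newform in the support of a cuspidal projector $e$ is residually reducible, then $e=0$.*

An affine curve has the homotopy type of a graph. So if a finite group $G$ acts freely on such a curve $Y'$, the trace induces an isomorphism
$$H^1(Y')_G\cong H^1(Y'/G). \tag{4.1}$$
It follows that $e$ acts on the cohomology of every quotient of a $Y(N)$ by a freely acting subgroup of $\mathrm{GL}_2(\mathbb Z/N)$. It commutes with pull-backs, traces and Hecke operators, and all trace maps between these curves are surjective.

We first prove a saturation lemma, by the $q$-expansion method of Mazur and Wiles (compare [W2, §2.1]).

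**Lemma 4.2.** *Let $N_0\ge5$ be prime to $p$, and let $Y=Y_1(N_0p)$. Let $\mathbb T\subset\mathrm{End}\,H^1(Y)$ be the $\mathcal R$-algebra generated by all classical Hecke and diamond operators. Let $\mathfrak n$ be a maximal ideal with $U_p\notin\mathfrak n$, and with $U_\ell\in\mathfrak n$ for some $\ell\mid N_0$. Then every element of $\mathbb T_{\mathfrak n}[1/p]$ that preserves $H^1(Y)_{\mathfrak n}$ lies in $\mathbb T_{\mathfrak n}$.*

*Proof.* By flat base change we may use coefficients $\mathbb Z_p$. Let $O=\mathbb Z_p[\zeta_{N_0p}]$, with uniformizer $\pi$. The curve $X_1(N_0p)$ has a semistable model $\mathcal X/O$ whose special fibre consists of two Igusa curves [KM, 13.11]. The cusps form a divisor $C$ of disjoint smooth sections, with the usual local parameters. The cusps $\infty$ and $j/p$, for $0<j<p$, lie on one component. The cusp $0$ lies on the other.

The generalized Jacobian $\mathcal J=\mathrm{Pic}^0(\mathcal X,C)$ is a semi-abelian scheme. Its cotangent space is $\mathcal M=H^0(\mathcal X,\omega_{\mathcal X/O}(C))$, a lattice of weight-two modular forms. Endomorphisms of its generic fibre extend to $\mathcal J$ [FC, I.2.7], so $\mathbb T$ acts on $\mathcal M$.

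We have $H_1(\mathcal J(\mathbb C),\mathbb Z)=H_1(Y,\mathbb Z)$. So a Hecke operator that is divisible by $p$ on $H^1(Y,\mathbb Z)$ is divisible by $p$ on $\mathcal J$, and hence on $\mathcal M$. It therefore suffices to show that $\mathrm{Hom}_O(\mathcal M_{\mathfrak n},O)$ is free of rank one over $\mathbb T_{\mathfrak n}\otimes O$.

This module is faithful. It is generated by the coefficient $a_1$ provided the following holds: every $h\in\mathcal M_{\mathfrak n}/\pi$ with constant $q$-expansion at $\infty$ is zero. Replacing $h$ by $(U_\ell-1)h$, where $U_\ell-1$ is invertible, we may assume that the expansion is zero. Then $h$ and $U_ph$ vanish on the first component.

As differentials, $U_ph=\sum_{j=0}^{p-1}\rho_j^*h$, where $\rho_j(\tau)=(\tau+j)/p$. Expand each term at the cusp $0$, with parameter $q_0=e^{-2\pi i/(N_0p\tau)}$.

- We have $\rho_0^*q_0=q_0^p$. So $\rho_0^*h$ vanishes modulo $\pi$.
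- For $j\neq0$, the map $\rho_j$ pulls the parameter at $j/p$ back to a root of unity times $q_0$. So $\rho_j^*h$ vanishes modulo $\pi$, because $h$ vanishes on the first component.

Hence $U_ph$ vanishes on both components. Since $U_p$ is invertible, $h=0$. ∎

*Proof of Theorem 4.1.* Suppose that $e\neq0$.

**Step 1: we may assume that the support contains an ordinary form of level not divisible by $p^2$.**

Choose $N=N_0p^r$, with $p\nmid N_0$ and $N_0\ge5$, such that $eH^1(Y(N))\ne0$. Let $G$ be a Sylow $p$-subgroup of $\mathrm{GL}_2(\mathbb Z/p^r)$. By Nakayama's lemma and (4.1), $eH^1(Y(N)/G)\neq0$. So the support contains a form $g$ whose local representation at $p$ has a vector fixed by the pro-$p$ Iwahori subgroup.

Some twist of $g$ by a Dirichlet character modulo $p$ then has level not divisible by $p^2$. We claim that one such twist is ordinary. There are three cases.

- If the level is prime to $p$, a non-unit $a_p$ would make the residual representation irreducible at $p$ [Ed, Theorem 2.6].
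- If the form is Steinberg at $p$, then $a_p$ is a root of unity.
- Otherwise $p$ is odd and the nebentypus is ramified at $p$. There are then two such twists, with slopes summing to $1$. If both slopes were positive, the residual representation would be irreducible at $p$ [Sav, Theorem 6.11].

Since $g$ is residually reducible, the claim follows.

Composing a character modulo $p$ with the Weil pairing gives a unit-valued locally constant function on each $Y(N)(\mathbb C)$. Multiplication by it twists the Galois action on $H^1$. Conjugating $e$ by this multiplication gives a cuspidal projector with twisted support. So we may assume that $g$ itself is ordinary, of level not divisible by $p^2$.

By residual reducibility and [W1, Theorem 2], there are characters $\psi_1,\psi_2$ of order prime to $p$, with $\psi_1$ unramified at $p$, such that
$$a_\ell(g)\equiv\psi_1(\ell)+\ell\psi_2(\ell)\quad(\ell\notin S),\qquad a_p(g)\equiv\psi_1(p),\qquad\epsilon_g\equiv\psi_1\psi_2 .$$
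The product $\psi_1\psi_2$ is even. Extend $\psi_1$ by zero at the primes of $S\setminus\{p\}$, and $\psi_2$ by zero at the primes of $S$.

Enlarge $N_0$ and put $Y=Y_1(N_0p)$. Then $g$ has a stabilization on $Y$ with unit $U_p$-eigenvalue and with $U_\ell=0$ for all $\ell\mid N_0$. It is congruent to the weight-two Eisenstein eigenform
$$\mathcal G=\sum_{n\ge1}\Bigl(\sum_{d\mid n}\psi_1(n/d)\psi_2(d)\,d\Bigr)q^n$$
of the same level. Let $\mathfrak n\subset\mathbb T$ be their common maximal ideal. Then $eH^1(Y)_{\mathfrak n}\ne0$.

**Step 2: modular symbols between elements of $\mathbb Z_{(p)}$ are integral on $eH^1(Y)$.**

A cuspidal class $x$ has a canonical Manin–Drinfeld lift to $H^1_c\otimes\mathcal K$. This defines $\int_r^sx\in\mathcal K$ for $r,s\in\mathbb P^1(\mathbb Q)$, compatibly with pull-backs, traces and Hecke operators. If $x$ is integral and $r,s$ define the same cusp, then $\int_r^sx\in\mathcal R$. We claim that
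$$\int_r^sx\in\mathcal R\qquad\text{for all }x\in eH^1(Y)\text{ and }r,s\in\mathbb Z_{(p)}. \tag{4.2}$$

Let $Y_n$ be the curve of $G_n=\Gamma_1(N_0p)\cap\Gamma_0(p^{n+1})$, and let $Y'=Y(N_0p^{n+1})$. Put $v=\left(\begin{smallmatrix}1&0\\N_0p&1\end{smallmatrix}\right)$. It acts freely on $Y'$ with order $p^n$, and its powers represent $G_n\backslash G_0$.

Every element of $\mathbb Z_{(p)}$ is an integer translate of an element of $p^{n+1}\mathbb Z_{(p)}$. The latter define cusps of $Y'$ fixed by $v$. Hence $G_0r=G_nr$ for every $r\in\mathbb Z_{(p)}$, and we may take $r,s\in p^{n+1}\mathbb Z_{(p)}$.

For cuspidal $y\in H^1(Y_n)$ put $I(y)=\int_r^sy\in\mathcal K/\mathcal R$. Let $\mathrm{tr}$ be the trace from $Y_n$ to $Y$. Fix a prime $\ell\equiv1\pmod{N_0p}$. Then the following hold.

(a) $I(\mathrm{tr}\,y)=p^nI(y)$. This is because $v$ fixes both cusps.

(b) $I(T_\ell y)=(\ell+1)I(y)$. Indeed, $\ell r$ and all $(r+j)/\ell$ lie in $G_0r=G_nr$, and likewise for $s$.

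(c) If $y\in eH^1(Y_n)$ and $\mathrm{tr}\,y=0$, then $I(y)=0$.

To prove (c), let $y'$ be the pull-back of $y$ to $Y'$. Then $\sum_i(v^i)^*y'=0$. By (4.1) and the injectivity of pull-back, $y'=(v^*-1)y''$ for some $y''\in H^1(Y')$. Replacing $y''$ by $ey''$ makes it both integral and cuspidal. Hence
$$\int_r^sy=\int_s^{vs}y''-\int_r^{vr}y''\in\mathcal R .$$

Now let $Q\in\mathbb Z[X]$ be the characteristic polynomial of $T_\ell$ on the cuspidal cohomology of $Y$. By the Weil bound, $Q(\ell+1)\ne0$. Choose $n$ with $p^n\in Q(\ell+1)\mathbb Z_p$.

Given $x\in eH^1(Y)$, write $x=\mathrm{tr}\,y$ with $y\in eH^1(Y_n)$. Then $\mathrm{tr}\,Q(T_\ell)y=0$. By (b) and (c), $Q(\ell+1)I(y)=0$. By (a), $I(x)=p^nI(y)=0$. This proves (4.2).

**Step 3: all modular symbols are integral on $eH^1(Y)_{\mathfrak n}$.**

For $x\in eH^1(Y)_{\mathfrak n}$ and $r\in\mathbb Q$, put $\varphi_x(r)=\int_\infty^rx\in\mathcal K/\mathcal R$. A single power of $p$ kills all these values.

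Suppose that $r\notin\mathbb Z_{(p)}$. The $p$ points $(r+j)/p$ then define one cusp of $Y$. Hence $\varphi_{U_p^mx}(r)=p^m\varphi_x(r/p^m)$ for all $m$. Since $U_p$ is invertible, $\varphi_x(r)=0$.

By (4.2), $\varphi_x$ is constant on $\mathbb Z_{(p)}$. For $\ell\mid N_0$ this gives $\varphi_{U_\ell x}(0)=\ell\varphi_x(0)$. Since $U_\ell-\ell$ is invertible, $\varphi_x(0)=0$.

Thus $\varphi_x=0$. As $H^1_c(Y)=\mathrm{Hom}_{G_0}(\mathrm{Div}^0\,\mathbb P^1(\mathbb Q),\mathcal R)$, the Manin–Drinfeld lift of $eH^1(Y)_{\mathfrak n}$ lies in $H^1_c(Y)_{\mathfrak n}$.

**Step 4: duality.**

Let $e_c$ be the composite of $H^1_c(Y)_{\mathfrak n}\to H^1(Y)_{\mathfrak n}$, the map $e$, and the Manin–Drinfeld lift. By Step 3 it is an endomorphism of $H^1_c(Y)_{\mathfrak n}$.

Twist the cup product by the Atkin–Lehner involution. This gives a perfect pairing $H^1_c(Y)\times H^1(Y)\to\mathcal R$ for which every element of $\mathbb T$ is self-adjoint. Let $e^\dagger\in\mathrm{End}\,H^1(Y)_{\mathfrak n}$ be the adjoint of $e_c$. It is zero on the Eisenstein part.

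The algebra $\mathbb T_{\mathfrak n}[1/p]$ is the product of a cuspidal factor $\mathbb T^0$ and an Eisenstein factor. The rational cuspidal cohomology is free of rank two over $\mathbb T^0$. The pairing is alternating on it, so it factors through the exterior square over $\mathbb T^0$. Consequently
$$e+e^\dagger=\operatorname{tr}_{\mathbb T^0}(e),\qquad ee^\dagger=\det\nolimits_{\mathbb T^0}(e),$$
where the right sides are extended by zero on the Eisenstein factor.

Both elements preserve $H^1(Y)_{\mathfrak n}$. By Lemma 4.2 they lie in the local ring $\mathbb T_{\mathfrak n}$. Neither is $1$, because both kill $\mathcal G$.

The determinant is idempotent, so it is $0$. Thus $e$ has rank at most one over each local factor of $\mathbb T^0$. Its trace is then idempotent, so it is also $0$. Hence $eH^1(Y)_{\mathfrak n}=0$, contrary to Step 1. ∎

## 5. The congruence

We also write $z$ for its restriction to $\varepsilon W$ followed by projection to the $\eta$-part.

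**Theorem 5.1.** *Let $T\subset W_f$ be a lattice that is a Galois-equivariant quotient of some $M_{N,k}$. Then $\Phi^{-1}z$ is an automorphism of $\mathcal R\otimes\varepsilon T$, and it is unipotent modulo $\varpi$. Moreover, $d(T,z)=0$.*

*Proof.* Let $\mathfrak m$ be the ideal of the abstract Hecke algebra generated by $\varpi$ and the elements
$$\ell T'_\ell-(\chi_1+\chi_2)(\mathrm{Fr}_\ell),\qquad \ell^3S'_\ell-\chi_1\chi_2(\mathrm{Fr}_\ell)\qquad(\ell\notin S).$$
The cuspidal constituents of $M_{N,\mathfrak m}$ are exactly those constituents of $M_N$ with semisimplified reduction $\chi_1\oplus\chi_2$.

Consider a simple subquotient of the boundary module $D_{N,\mathfrak m}$, with $\tau_a=\alpha(a)$ and $A_a=\beta(a)$. By (3.2) and Brauer–Nesbitt,
$$\alpha\bar\kappa\oplus\beta\bar\kappa^2\cong\chi_1\oplus\chi_2. \tag{5.1}$$
In particular $M_{N,\mathfrak m}\in\mathcal C$.

Extend $z$ to all of $M_N[1/p]$ by letting it be $\Theta u$ on the Eisenstein part, through the residue map. Propositions 3.1 and 3.2 give
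$$z(\xi\delta_N)=(c^2-\sigma_c)^{-2}\,\xi\,{}_c\mathbf z_N\qquad\text{in }\mathbf H^1(M_N)\otimes\mathcal K \tag{5.2}$$
for all $\xi$. The $\xi\delta_N$ generate $M_N$, so $z$ is integral. Hence $\Xi=\Phi^{-1}z$ is an endomorphism of $\mathcal R\otimes\varepsilon M_{N,\mathfrak m}$.

By Hensel's lemma this module is a direct sum of two $\Xi$-stable summands. On one, $\Xi-1$ is topologically nilpotent. On the other it is invertible. Let $e$ be the projector onto the second summand, extended by zero to $\mathcal R\otimes M_N$. We check that $e$ is a cuspidal projector.

Filter $\mathrm{Res}(M_{N,\mathfrak m})/\varpi$ by boundary submodules with simple quotients. By (5.1), $\Theta u$ is $\phi_1$ or $\phi_2$ on each quotient, so it agrees there with $\Phi$. Thus $\Xi-1$ is topologically nilpotent on the Eisenstein part, and $e$ is zero there.

On cuspidal parts, both $z$ and $\Phi$ are natural. So $e$ commutes with all Galois-equivariant maps between the $M_N$.

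The support of $e$ is residually reducible, so $e=0$ by Theorem 4.1. Therefore $\Xi$ is unipotent modulo $\varpi$ on $\mathcal R\otimes\varepsilon M_{N,\mathfrak m}$.

By (3.1), the given quotient map induces a surjection
$$(M_{N,\mathfrak m}/\varpi)\otimes\mathrm{Sym}^{k-2}\mathbb F_p^2\longrightarrow T/\varpi .$$
It commutes with $\Phi$ by naturality. It commutes with $z$ by (3.1), (5.2) and Proposition 3.1, because each factor involving $c$ reduces to $1-\sigma_c$. So $\Phi^{-1}z$ is unipotent on $\mathcal R\otimes\varepsilon T/\varpi$. By (D1) and Lemma 2.2,
$$d(T,z)=d(T/\varpi,\Phi)=d(\chi_1,\phi_1)+d(\chi_2,\phi_2)=0.\qquad∎$$

## 6. Removing the local term from Kato's inequality

The term $\mathbf H^2_p$ in (K3) can be non-zero, for instance at a prime of split multiplicative reduction. We remove it by twisting. The determinant used below is that of [BT2, §3], formed with twists of large $p$-power order.

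**Proposition 6.1.** *If $f$ is residually reducible, then $\mathscr L_f^\theta\in\Lambda[1/p]$ for every $\theta$.*

*Proof.* Fix a multiple $N_1\ge5$ of the level of $f$, supported on $S$. Fix a lattice $T\subset W_f$ that is a quotient of $H^1(Y_1(N_1)_{\overline{\mathbb Q}},\mathrm{Sym}^{k-2}\mathcal T)(2)\otimes\mathcal O$. Fix non-zero $x,y\in T$ with $\iota x=-\theta(-1)x$ and $\iota y=\theta(-1)y$.

Let $m$ be prime to $p$, and add its prime factors to $S$. Let $\Pi$ be the maximal $p$-quotient of $\mathrm{Gal}(\mathbb Q(\zeta_m)^+/\mathbb Q)$. The Galois module $T[\Pi]=T\otimes\mathcal O[\Pi]$ lies in $\mathcal C$. It is a quotient of the cohomology of $Y_1(N_1)\otimes\mathbb Q(\zeta_m)$, and hence of some $M_{N,k}$. By Proposition 3.1,
$$z(x\otimes1)\in\mathbf H^1(T[\Pi])\otimes\mathcal R .$$

Let $\mathbb W$ be the $\theta$-quotient of the cyclotomic deformation $T[\Pi]\otimes\widetilde\Lambda$. It is free of rank two over $\Lambda[\Pi]$. Put
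$$C_\Pi=\mathrm{Cone}\bigl(R\Gamma(G_S,\mathbb W)\to R\Gamma(\mathbb R,\mathbb W)\bigr)[-1].$$
For finite coefficients this construction has cohomology only in degrees $1$ and $2$, by Poitou–Tate duality. So $C_\Pi$ is perfect of amplitude $[1,2]$ and commutes with base change; see [Ne, §§4.2, 5.7] and [BT2, §3.4].

The module $T[\Pi]\otimes\widetilde\Lambda$ has no higher cohomology at $\mathbb R$. By right exactness, $H^2(C_\Pi)$ is therefore a quotient of $\mathbf H^2(T[\Pi])$. By Lemma 2.1, $C_\Pi\otimes\mathcal R$ is a free $\mathcal R[\Pi]$-module in degree one. Its rank is two, by the Euler characteristic formula.

The vector $y\in H^0(\mathbb R,\mathbb W)$ gives a class $\tilde y\in H^1(C_\Pi)$. Since $2$ kills $H^1(\mathbb R,\mathbb W)$, the image of $2z(x\otimes1)$ lifts to some $\tilde z\in H^1(C_\Pi)\otimes\mathcal R$. Define $\mathscr L_\Pi\in\mathcal R[\Pi]$ as the coordinate of $\tilde z\wedge\tilde y$ in a $\Lambda[\Pi]$-basis of $\det^{-1}C_\Pi$. It does not depend on the lift.

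Let $\psi$ be a character of $\Pi$, and write $W_f\otimes\psi=W_{f_\psi}$. Specialize $C_\Pi$ at $\psi$ and invert $p$. Its $H^2$ becomes $\mathbf H^2(W_{f_\psi})^\theta$. Its $H^1$ becomes an extension of $\mathbf H^1(W_{f_\psi})^\theta$ by the free module on $\tilde y$. Moreover, $z(x)$ generates $Z_{f_\psi}^\theta$. So $\psi(\mathscr L_\Pi)$ is a choice of the generator $\mathscr L^\theta_{f_\psi}$.

Let $\mathscr L\in\mathcal R$ be the value at the trivial character. Up to $\Lambda^\times$ it is independent of $m$. Indeed, adding a prime $\ell$ to $S$ multiplies both $z$ and the determinant lattice by $\mathcal E_\ell$.

By local duality, $\mathbf H^2_p(W_{f_\psi})\neq0$ only if $W_f^*\otimes\psi^{-1}$ has non-zero invariants over $\mathbb Q_p(\mu_{p^\infty})$. This field is totally ramified, and $\psi$ is unramified at $p$. So this happens for at most two values of $\psi(p)$, which do not depend on $m$. Choose a power $p^b$ that kills those of the two values that are $p$-power roots of unity. Put $h=\mathrm{Fr}_p^{p^b}\in\Pi$.

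If $\psi(h)\neq1$, then $\psi(\mathscr L_\Pi)$ has no poles, by (K3). Therefore
$$(h-1)\mathscr L_\Pi\in\Lambda[1/p][\Pi]\cap\mathcal R[\Pi]=\Lambda[\Pi].$$
So the coefficients of $\mathscr L_\Pi$ are constant modulo $\Lambda$ on the cosets of $\langle h\rangle$. Summing them gives
$$\mathscr L\in\Lambda+\operatorname{ord}(h)\,\mathcal R .$$

For $m=p^{p^n}-1$, the order of $h$ is at least $p^{n-1-b}$. Since $\Lambda$ is $p$-adically closed in $\mathcal R$, letting $n$ grow gives $\mathscr L\in\Lambda$. ∎

## 7. Proofs of the main results

*Proof of Theorem A.* Choose a lattice as in Theorem 5.1. By that theorem and (D2), summed over all $\eta$,
$$\dim_F\bigl(\mathbf H^1(W_f)/Z_f\bigr)=\dim_F\mathbf H^2(W_f).$$
So the degrees of the divisors of the $\mathscr L^\theta_f$ sum to zero. These divisors are effective, by Proposition 6.1. Hence they are all zero. This proves the theorem at the primes not containing $p$.

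Now let $p$ be odd, and let $\mathfrak p$ be the prime $(\varpi)$ in the $\eta$-component. The space $\varepsilon W_f$ has dimension one. By Theorem 5.1, $\Phi^{-1}z$ acts on it by a unit of $\mathcal R$. Hence $z(\mathcal R\otimes\varepsilon T)=\mathcal H(T)$ for every stable lattice $T\subset W_f$.

By (K2), the $\eta$-part of $z$ vanishes on $(1-\varepsilon)T$. The factors $\mathcal E_\ell$ are units of $\mathcal R$, and $\mathbb H^2(T)_{\mathfrak p}=0$ by Lemma 2.1. After undoing the Tate twist, we obtain the inclusion in Theorem A, and both lengths are zero. ∎

*Proof of Corollary B.* The form $g=f^*$ is also residually reducible. Put $W=V_g(k/2)$, so that $W^*(1)=V_f(k/2)$.

The local $L$-factors of $f$ and $g$ have no pole at $k/2$. By local–global compatibility, including at $p$ [Sai], both $W$ and $W^*(1)$ therefore have no invariants at any finite prime, and both have $D_{\mathrm{cris}}^{\varphi=1}=0$. So the local $H^2$ vanishes at every prime, and the local $H^1$ vanishes away from $p$. Also, $\exp^*$ is injective on the one-dimensional space $H^1(\mathbb Q_p,W)/H^1_{\mathrm f}(\mathbb Q_p,W)$.

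Suppose that $H^1_{\mathrm f}(\mathbb Q,W^*(1))=0$. Poitou–Tate duality shows that $H^2(G_S,W)=0$ and that
$$H^1(G_S,W)\longrightarrow H^1(\mathbb Q_p,W)/H^1_{\mathrm f}(\mathbb Q_p,W)$$
is surjective. Its source has dimension one, by the Euler characteristic formula. So $\exp^*$ is injective on $H^1(G_S,W)$.

Let $\mathfrak p$ be the height-one prime that specializes $V_g$ to $W$. By Nakayama's lemma, $\mathbb H^2(V_g)_{\mathfrak p}=0$. By Theorem A, some $\mathbf z_\gamma$ generates $\mathbb H^1(V_g)_{\mathfrak p}$. Since $\mathbb H^1(V_g)/\mathfrak p$ injects into $H^1(G_S,W)$, the specialization of $\mathbf z_\gamma$ has non-zero dual exponential. By (K2), $L(f,k/2)\neq0$. ∎

*Proof of Corollary C.* An abelian subgroup of $\mathrm{GL}_2(\mathbb F_2)$ acts reducibly over $\overline{\mathbb F}_2$. So under either hypothesis the newform of $E$ is residually reducible, and so are all its twists.

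By inflation–restriction, the isotypic parts of the rational Selmer group of $E/K$ are the Bloch–Kato Selmer groups over $\mathbb Q$ of the twists of $V_pE$. Corollary B gives $L(E,\chi^{\pm1},1)\neq0$, with the sign depending on conventions. These two values are complex conjugates, so $L(E,\chi,1)\ne0$. The last assertion follows from $L(E/K,s)=\prod_\chi L(E,\chi,s)$. ∎
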